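\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\newcommand{\detp}{\operatorname{det}'}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathsf m}
\newcommand{\ma}{\mathsf a}

\begin{document}

\title{Zeta Determinants as Finite Parts of Combinatorial Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the combinatorial Laplacians $\Delta_N$ defined by Whitney forms on the $N$-fold edgewise subdivisions of a triangulated closed Riemannian manifold. We show that $\log\detp(N^{-2}\Delta_N)$ is, up to $O(N^{-\eps})$, the sum of a polynomial in $N$ with locally determined coefficients, a multiple of $\log N$, and the logarithm of the zeta determinant of the Hodge Laplacian. This holds for every metric, dimension and form degree.

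The local part of the constant term vanishes by parity for all metrics on an odd-dimensional torus with its regular triangulation, but it does not vanish in general. The expansion is also proved for functions on curved polyhedra, and for the number of spanning trees of rectilinear lattice domains in any dimension.
\end{abstract}

\maketitle

\section*{Introduction}

The Hodge Laplacian $\Delta$ on $q$-forms over a closed $n$-dimensional Riemannian manifold has a \emph{zeta function} $\zeta(s)=\sum_{\lambda>0}\lambda^{-s}$ and a \emph{zeta determinant}, defined by $\log\detp\Delta=-\zeta'(0)$ (Ray and Singer \cite{RS}). A triangulation provides finite-dimensional versions $\Delta_N$ of $\Delta$: one subdivides it so that each edge is cut into $N$ parts, and restricts the de Rham complex to Whitney forms (Whitney \cite{W}, Dodziuk \cite{D}). Dodziuk and Patodi \cite{DP} proved that the eigenvalues of such operators converge to those of $\Delta$, and that the zeta functions converge for $\operatorname{Re}s>n/2$. The product $\detp\Delta_N$ of the nonzero eigenvalues diverges. M\"uller's proof of the Ray--Singer conjecture \cite{Mu} works with combinations in which the divergence cancels. For a single operator, the problem is whether $\log\detp\Delta_N$ has an asymptotic expansion down to a constant term, and whether this constant is $\log\detp\Delta$; cf.\ Reshetikhin and Vertman \cite{RV} and Vertman \cite{V}. In physical terms, one asks whether the lattice and zeta regularizations of a free field agree.

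Expansions of this kind are known for graph Laplacians in flat geometries. Duplantier and David \cite{DD} treated rectangles and two-dimensional tori, and Kenyon \cite{K} treated simply connected rectilinear polygons. Flat tori of any dimension are due to Chinta, Jorgenson and Karlsson \cite{CJK}, see also \cite{V}. The most general results are those of Finski \cite{Fi} and of Izyurov and Khristoforov \cite{IK}, on flat surfaces with corners and cone points; see also Greenblatt \cite{Gr}. Variable coefficients have been treated in dimension one (Forman \cite{Fo}) and as a potential on a flat two-torus (Chaumard \cite{Ch}). To our knowledge the problem has remained open for curved manifolds, and in dimensions $n\ge3$ even for flat domains whose spectrum is not explicit.

We solve it for all closed Riemannian manifolds, by proving that
\begin{equation}\label{0.1}
\log\detp(N^{-2}\Delta_N)=\sum_{j=0}^n b_jN^{n-j}-2\zeta(0)\log N+\log\detp\Delta+O(N^{-\eps})
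\end{equation}
for every $\eps<1$. The $b_j$ are \emph{locally determined}: they are sums of integrals, over the simplices, of universal functions of finite jets of the metric. So the zeta determinant is the only global contribution to the constant term. The same formula holds for functions on polyhedra with curved faces, and it gives the number of spanning trees of a rectilinear domain in $\Z^n$ up to a factor $1+o(1)$. (Section 1.)

The proof starts from an expansion of a resolvent trace of $\Delta_N$ in powers of $N$, uniform in the spectral parameter $-\mu^2$. It is effective when $\mu\ge N^\delta$, however small $\delta>0$ is. (Section 2.) Finite element estimates are effective when $\mu\le N^\delta$ and $\delta$ is small. The two ranges overlap, and this forces the coefficients to have the asymptotic behavior that we need, without any explicit knowledge of lattice Green functions. (Section 3.) Integration in $\mu$ then gives \eqref{0.1}. The local constant $b_n$ vanishes for every metric on a regularly triangulated torus of odd dimension. It does not vanish in general, not even on the two-torus. (Section 4.)

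The method is modeled on Grubb's treatment of canonical traces and determinants \cite{G}, which builds on Grubb and Seeley \cite{GS}. There, a resolvent integral is split into three ranges, the leading nonlocal coefficient is identified with a finite part integral modulo local terms, and the local terms are removed by parity when the dimension permits. Here the large parameter is $N$, and lattice models take the place of symbols. A joint expansion in the resolvent and mesh parameters was used for flat tori in \cite{V}, and comparison with model cones was used for flat surfaces in \cite{IK}.

\section{Combinatorial Laplacians}

Let $K$ be a finite connected simplicial complex in which every simplex is a face of an $n$-simplex, $n\ge1$. We assume that the vertices of each simplex are ordered, compatibly with passage to faces. We regard the vertices as unit vectors in a Euclidean space, and use the same letter for a simplex and for its vertex set. The letter $\tau$ is reserved for $n$-simplices, and $\N$ includes $0$.

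For $\sigma=\{v_0<\dots<v_d\}$ and $N\in\Z$, let $E^N_\sigma=\{x\in\R^\sigma\mid\sum x_v=N\}$. This affine space is triangulated by the hyperplanes
\[
x_{v_i}+x_{v_{i+1}}+\dots+x_{v_j}\in\Z,\qquad 1\le i\le j\le d .
\]
These triangulations are compatible with passage to faces and with translation by $\Z^\sigma$. For $N\ge1$ they triangulate the dilated polyhedron $N|K|$. Scaling by $h=1/N$ gives the \emph{edgewise subdivision} $K_N$ of $K$, cf.\ \cite{EG}.

We call the $n$-simplices of these triangulations \emph{cells}. A cell $c\subset E^N_\tau$ can be written $c=p+\theta$, where $p\in\Z^\tau$ is given by $p_v=\min_cx_v$. Its \emph{shape} $\theta$ lies in $[0,1]^\tau\cap E_\tau^{|\theta|}$ for an integer $|\theta|\in[1,n]$, so there are finitely many shapes. The cells of $N\tau$ are the $p+\theta$ with $p\in\N^\tau$ and $|p|=N-|\theta|$. The barycenter of $c$ is denoted $x_c$.

An example is the \emph{Kuhn triangulation} of $\R^n$, cut out by the hyperplanes $z_i\in\Z$ and $z_i-z_j\in\Z$, with the vertices of each simplex ordered by $\sum z_i$. Its edgewise subdivision is its image under $z\mapsto hz$.

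\begin{definition}\label{def}
We consider operators $P$ and $P_N$ in the following cases.
\begin{enumerate}
\item $K$ is a smooth triangulation of a closed Riemannian manifold, and $0\le q<n$. Here $P=d^*d$ on $q$-forms. The operator $P_N$ is defined by the quadratic form $\|du\|^2$ on the Whitney $q$-forms of $K_N$, with the $L^2$ inner product.
\item $|K|$ is a piecewise linear manifold, possibly with boundary, each closed $n$-simplex carries a smooth Riemannian metric, and $q=0$. The form $\|du\|^2$ defines $P$ on $H^1(|K|)$, and it defines $P_N$ on the continuous piecewise linear functions of $K_N$, both with the $L^2$ inner product.
\item $\Omega\subset\R^n$ is a connected finite union of closed unit lattice cubes which is a piecewise linear manifold, $K$ is its Kuhn triangulation, and $q=0$. Here $P$ is the Neumann Laplacian, and $N^{-2}P_N$ is the Laplacian of the graph $\Gamma_N$ formed by the vertices and edges of $\Z^n$ that lie in $N\Omega$.
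\end{enumerate}
\end{definition}

We write $\zeta(P,s)$ for the sum of $\lambda^{-s}$ over the positive eigenvalues of $P$. Integrals over a simplex refer to Lebesgue measure in barycentric coordinates; over a vertex they are evaluations.

\begin{theorem}\label{main}
{\rm (i)} In each of the cases {\rm (1)--(3)}, $\zeta(P,s)$ extends meromorphically to $\mathbb C$ and is regular at $0$. Set $\log\detp P=-\partial_s\zeta(P,0)$. There are numbers $b_0,\dots,b_n$ and $\eps>0$ such that for $N\to\infty$,
\begin{equation}\label{1.1}
\log\detp(N^{-2}P_N)=\sum_{j=0}^n b_jN^{n-j}-2\zeta(P,0)\log N+\log\detp P+O(N^{-\eps}).
\end{equation}
In case {\rm (1)}, any $\eps<1$ can be used.

{\rm (ii)} In the cases {\rm (1)} and {\rm (2)},
\begin{equation}\label{1.2}
b_j=\sum_{\sigma\in K}\int_\sigma b_{j,\sigma}(y)\,dy,\qquad b_{j,\sigma}\in C^\infty(\sigma).
\end{equation}
The value $b_{j,\sigma}(y)$ depends only on $q$, the ordered star of $\sigma$, the barycentric coordinates of $y$, and the $j$-jets at $y$ of the metrics on the simplices $\tau\supset\sigma$, written in barycentric coordinates.

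{\rm (iii)} In case {\rm (3)}, $b_j$ is the sum over $x\in\Omega\cap\Z^n$ of a universal number that depends only on which of the $2^n$ unit cubes at $x$ belong to $\Omega$.
\end{theorem}

The proof is completed in Section 4. The nonzero spectrum of the Hodge Laplacian in degree $q$ is the union of the nonzero spectra of $d^*d$ in degrees $q$ and $q-1$, and likewise for Whitney forms. So we have:

\begin{corollary}\label{hodge}
For every smoothly triangulated closed Riemannian manifold and every $0\le q\le n$, the expansion \eqref{0.1} holds, with coefficients as in \eqref{1.2}.
\end{corollary}

The graph $\Gamma_N$ has $N^n\vol\Omega+O(N^{n-1})$ vertices, so the matrix-tree theorem gives:

\begin{corollary}
In case {\rm (3)}, the number $t_N$ of spanning trees of $\Gamma_N$ satisfies
\[
\log t_N=\sum_{j=0}^n b_jN^{n-j}-\bigl(n+2\zeta(P,0)\bigr)\log N+\log\frac{\detp P}{\vol\Omega}+O(N^{-\eps}).
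\]
\end{corollary}

\section{Resolvent traces on the lattice}

We work with $q$-cochains on $N|K|$. The \emph{type} of a cell $c=p+\theta\subset N\tau$ is the triple $(\tau,\theta,w)$, where $w=\{v\in\tau\mid p_v=0\}$ records which walls of $N\tau$ the cell touches. In all three cases $N^{-2}P_N=M^{-1}Q$, where $M$ and $Q$ are the matrices of forms
\begin{equation}\label{2.1}
M(u,u')=\sum_c\mm_c(u|_c,u'|_c),\qquad Q(u,u')=\sum_c\ma_c(du|_c,du'|_c)
\end{equation}
with the following structure.
\begin{itemize}
\item[(S)] For each type there are symmetric forms $\mm(y,h)$ on the $q$-cochains of $\theta$ and $\ma(y,h)$ on their coboundaries, such that $\mm_c=\mm(hx_c,h)$ and $\ma_c=\ma(hx_c,h)$. They are uniformly positive definite and smooth on $E^1_\tau\times[0,1]$, and are bounded together with all derivatives.
\end{itemize}

In the cases (1) and (2), extend the metric $g$ from $\tau$ to $E^1_\tau$ so that it is constant outside a compact set. Let $\mm$ and $\ma$ be the $L^2$ products of Whitney forms on $\theta$ for the metric whose coefficients at $z$ are $g(y+h(z-x_\theta))$. The $L^2$ products on $hc$ are then $h^{n-2q}\mm_c$ and $h^{n-2q-2}\ma_c$, as required.

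In case (3), let $\nu(e)$ be the number of cells containing the simplex $e$, and take
\begin{equation}\label{2.2}
\mm_c(u,u)=\sum_{x}\frac{u(x)^2}{\nu(x)},\qquad \ma_c(du,du)=\sum_{e}\frac{du(e)^2}{\nu(e)} .
\end{equation}
Here $x$ runs through the vertices of $c$, and $e$ through its $n$ axis-parallel edges, which form a path through all the vertices. The type of $c$ determines the smallest $\sigma\in K$ for which $N\sigma$ contains a given face of $c$, and it determines that face up to translation by $\Z^\sigma$. Hence it determines the weights.

Fix $k=n+2$ and $f(\lambda)=\lambda(1+\lambda)^{-k-1}$. Since $f(0)=0$, the large nullspace of $P_N$ will play no role. We write the spectral parameter as $\mu=N/L$, and set
\[
\Lambda=1+L,\qquad\kappa=\min\{1,L^2\},\qquad T=M+L^2Q .
\]
Then $f(P_N/\mu^2)=FM$, where
\begin{equation}\label{2.3}
F=(T^{-1}M)^{k-1}T^{-1}(L^2Q)T^{-1}.
\end{equation}
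Put $\rho(c)=\Tr(\mm_cF)$. For a collection $\varphi$ of functions $\varphi_\tau\in C^\infty(\tau)$, not required to agree on common faces, define
\[
Y_N(\varphi,\mu)=\sum_c\varphi(hx_c)\rho(c),\qquad\text{so that}\quad Y_N(1,\mu)=\Tr f(P_N/\mu^2).
\]

The definition of $\rho$ makes sense on any \emph{lattice}. By this we mean a connected complex made of $n$-simplices, possibly infinite, with a bounded number of cells at each vertex, and with uniformly bounded and uniformly positive forms $\mm_c$, $\ma_c$. The distance between two cells of a lattice is the least number of steps between them, a step joining cells with a common vertex.

\begin{lemma}\label{CT}
Let $c_0$ be a cell of a lattice and let $\ell\ge1$. Suppose that the forms depend smoothly on parameters $(y,h)$, with
\[
|\partial_y^\alpha\partial_h^j\mm_c|+|\partial_y^\alpha\partial_h^j\ma_c|\le C_{\alpha,j}\bigl(\ell+\dist(c,c_0)\bigr)^j .
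\]

{\rm (i)} The function $\rho(c_0)$ is smooth in $(y,h)$, and
\begin{equation}\label{2.4}
|\partial_y^\alpha\partial_h^j\rho(c_0)|\le C\kappa(\Lambda+\ell)^j .
\end{equation}
Its jet of any order at a point is determined by the jets of the forms, of the same order, at that point.

{\rm (ii)} If two such lattices agree within distance $R$ of $c_0$, the difference of their functions $\rho(c_0)$ satisfies \eqref{2.4} with an extra factor $e^{-\eps_0R/\Lambda}$.

The constants $C$ and $\eps_0>0$ are independent of $L$, $\ell$ and $R$.
\end{lemma}

\begin{proof}
We use exponential weights as in Combes and Thomas \cite{CT}. Let $|u|_c^2$ be the sum of the squares of the values of $u$ and of $L\,du$ on the faces of $c$. For $|s|\le1$, let $\mathcal V_s$ be the space of cochains with the norm
\[
\|u\|_s^2=\sum_ce^{2s\dist(c,c_0)/\Lambda}|u|_c^2,
\]
and let $\mathcal V'_s$ be the dual of $\mathcal V_{-s}$. On a $q$-simplex, let $\Lambda\psi$ be the least distance to $c_0$ of a cell containing it. On the faces of $c$, $\psi$ differs from $\dist(c,c_0)/\Lambda$ by at most $1/\Lambda$. Since $L\le\Lambda$, it follows that
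\[
\bigl|e^{s\psi-s\dist(c,c_0)/\Lambda}u-u\bigr|_c\le C|s|\,|u|_c .
\]
Thus $e^{s\psi}\colon\mathcal V_s\to\mathcal V_0$ and its inverse are uniformly bounded, and
\[
T(e^{-s\psi}u,e^{s\psi}u)\ge T(u,u)-C|s|\,\|u\|_0^2 .
\]
As $T(u,u)\ge\|u\|_0^2/C$, the Lax--Milgram lemma gives an $s_0>0$ such that $T^{-1}\colon\mathcal V'_s\to\mathcal V_s$ is uniformly bounded for $0\le s\le s_0$.

A sum of forms on the cells, the one on $c$ being bounded by $K_c|u|_c|u'|_c$, defines an operator $\mathcal V_s\to\mathcal V'_{s'}$ of norm at most
\begin{equation}\label{2.5}
\sup_cK_c\,e^{-(s-s')\dist(c,c_0)/\Lambda}.
\end{equation}
So for $s'<s$, the operators $M$ and $L^2Q$ are smooth functions of $(y,h)$ with values in $\mathcal L(\mathcal V_s,\mathcal V'_{s'})$. Their derivatives $\partial_y^\alpha\partial_h^j$ are $O((\Lambda+\ell)^j)$ and $O(\kappa(\Lambda+\ell)^j)$, respectively. By the resolvent identity, $T^{-1}$ is smooth with values in $\mathcal L(\mathcal V'_s,\mathcal V_{s'})$ for $0\le s'<s\le s_0$, and $\partial T^{-1}=-T^{-1}(\partial T)T^{-1}$. Now differentiate \eqref{2.3}, lowering $s$ a little at each factor. The matrix entries of $F$ on $c_0$ are bounded by a constant times its norm from $\mathcal V'_{s_0}$ to $\mathcal V_0$. This proves (i).

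For (ii) we may assume $R\ge20\Lambda$. Let $\chi=\chi_0(\Lambda\psi/R)$, where $\chi_0$ is a fixed Lipschitz function equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,\infty)$. Multiplication by $\chi$ carries cochains from either lattice to the other, with uniform bounds in $\mathcal V_s$ and $\mathcal V'_s$. The operators $M_1\chi-\chi M_2$ and $L^2(Q_1\chi-\chi Q_2)$ are sums over the cells where $\chi$ is not constant. These cells have distance at least $R/4$ from $c_0$. By \eqref{2.5}, both operators satisfy the preceding derivative bounds with an extra factor $e^{-(s-s')R/(8\Lambda)}$. Moreover,
\[
\chi T_2^{-1}-T_1^{-1}\chi=T_1^{-1}(T_1\chi-\chi T_2)T_2^{-1}.
\]
Moving $\chi$ through the product \eqref{2.3}, we write $F_1\chi-\chi F_2$ as a finite sum of products, each containing one exponentially small factor. Since $\chi=1$ on $c_0$, (ii) follows.
\end{proof}

For a face $\sigma\subset\tau$ with first vertex $e$, and $\alpha\in\N^{\tau\setminus\sigma}$, let $\partial_\sigma^\alpha$ denote differentiation $\alpha_v$ times in the direction $v-e$, for each $v\in\tau\setminus\sigma$.

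\begin{theorem}\label{lattice}
For each $J>n$ there are $C$ and $r$ such that for all $N\ge1$ and $L>0$,
\begin{equation}\label{2.6}
\Bigl|Y_N(\varphi,N/L)-\sum_{j<J}B_j(\varphi,L)N^{n-j}\Bigr|\le C\kappa\Lambda^JN^{n-J}\|\varphi\|_{C^r}.
\end{equation}
The coefficients are independent of $J$ and $N$, and have the form
\begin{equation}\label{2.7}
B_j(\varphi,L)=\sum_\tau\sum_{\emptyset\ne\sigma\subset\tau}\sum_{|\alpha|\le j}\int_\sigma B_{j,\tau,\sigma,\alpha}(y,L)\,\partial_\sigma^\alpha\varphi_\tau(y)\,dy .
\end{equation}
Here $B_{j,\tau,\sigma,\alpha}(\cdot,L)$ is $O(\kappa\Lambda^j)$ in $C^\infty(\sigma)$. Its value at $y$ depends only on $L$, $y$, the ordered star of $\sigma$, and the $j$-jets at $(y,0)$ of the forms of types $(\tau',\theta,w)$ with $\sigma\subset\tau'\setminus w$.
\end{theorem}

\begin{proof}
For $\sigma\in K$, and for $\sigma=\emptyset$, let
\[
X^N_\sigma=\bigcup_{\tau\supset\sigma}\{x\in E^N_\tau\mid x_v\ge0\text{ for }v\notin\sigma\}.
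\]
We make this a lattice by (S), using $w=\{v\in\tau\setminus\sigma\mid p_v=0\}$, and denote its function $\rho$ by $\rho_\sigma$. Note that $X^N_\emptyset=N|K|$. A cell $c=p+\theta\subset N\tau$ belongs to $X^N_\sigma$ for all $\sigma\subset\tau$. By inclusion and exclusion,
\begin{equation}\label{2.8}
\rho(c)=\sum_{\sigma\subset\tau}\tilde\rho_\sigma(c),\qquad\tilde\rho_\sigma(c)=\sum_{\sigma\subset\sigma'\subset\tau}(-1)^{\#(\sigma'\setminus\sigma)}\rho_{\sigma'}(c).
\end{equation}
Split $p=(p',p'')\in\N^\sigma\times\N^{\tau\setminus\sigma}$, and put $\ell=|p''|+|\theta|$, so that $|p'|=N-\ell$.

If $\sigma\ne\tau$, choose $v\in\tau\setminus\sigma$ with $p_v$ maximal; then $p_v\ge(\ell-n)/(n+1)$. In \eqref{2.8}, pair each $\sigma'\not\ni v$ with $\sigma'\cup\{v\}$. The two lattices agree where $x_v\ge1$, hence within distance $p_v-1$ of $c$. Lemma \ref{CT} therefore gives
\begin{equation}\label{2.9}
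|\tilde\rho_\sigma(c)|\le C\kappa e^{-\eps_1\ell/\Lambda}
\end{equation}
with some $\eps_1>0$. This also holds for $\sigma=\tau$, where $\ell\le n$. For $\sigma=\emptyset$ we have $\ell=N$, and the total contribution $O(\kappa N^ne^{-\eps_1N/\Lambda})$ goes into the remainder of \eqref{2.6}.

Now let $\sigma$ have dimension $d\ge0$ and first vertex $e$, and fix $\tau$, $\theta$ and $p''$. Translation by $-(p'+\ell e)$ carries each $X^N_{\sigma'}$ in \eqref{2.8} to $X^0_{\sigma'}$. It carries $c$ to the cell $c_0=p''+\theta-\ell e$, which is independent of $N$ and $p'$. After the translation, the forms of a cell $c'$ are evaluated at $(y+hx_{c'},h)$, where
\[
y=(1-h\ell)\eta+h\ell e,\qquad\eta=p'/(N-\ell)\in\sigma
\]
(for $\ell<N$). We now regard $\eta\in\sigma$ and $h\in[0,1/(2\ell)]$ as continuous parameters, and define
\[
U(\eta,h)=\varphi_\tau(y+hx_{c_0})\,\tilde\rho_\sigma(c_0).
\]
The argument of $\varphi_\tau$ stays in $\tau$. Since $|x_{c'}|\le C(\ell+\dist(c',c_0))$, Lemma \ref{CT} and the same pairing give
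\begin{equation}\label{2.10}
|\partial_\eta^\alpha\partial_h^iU|\le C\kappa(\Lambda+\ell)^ie^{-\eps_1\ell/\Lambda}\|\varphi\|_{C^{|\alpha|+i}},
\end{equation}
where $C$ and $\eps_1$ may depend on $\alpha$ and $i$.

The sum over $p'$ is evaluated by the Euler--Maclaurin formula
\[
N'^{-d}\sum_{|p'|=N'}u(p'/N')=\sum_{i<I}N'^{-i}\mathcal E_i(u)+O(N'^{-I}\|u\|_{C^r}),\qquad u\in C^\infty(\sigma).
\]
Here $\mathcal E_i(u)$ is a sum of integrals, over the faces of $\sigma$, of derivatives of $u$ of order $\le i$ with fixed smooth coefficients. To see this, fix a partition of unity subordinate to the sets $\{x_v>0\}$, $v\in\sigma$. Each piece is a sum over an orthant $\N^d$, to which the one-dimensional formula applies in each variable.

Take $N'=N-\ell$ and $I=J-n+d$. For $\ell\le N/2$, the quantity $h^d\sum_{p'}\varphi(hx_c)\tilde\rho_\sigma(c)$ equals
\begin{equation}\label{2.11}
\sum_{i<I}h^i(1-h\ell)^{d-i}\,\mathcal E_i\bigl(U(\cdot,h)\bigr)
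\end{equation}
up to an error bounded by
\begin{equation}\label{2.12}
C\kappa h^I(\Lambda+\ell)^Ie^{-\eps_1\ell/\Lambda}\|\varphi\|_{C^r}.
\end{equation}
By \eqref{2.10}, we can replace \eqref{2.11} by its Taylor polynomial of degree $I-1$ at $h=0$, with the same error. The coefficient of $h^i$ is $O(\kappa(\Lambda+\ell)^ie^{-\eps_1\ell/\Lambda})$. For $\ell>N/2$, both this polynomial and the original quantity are bounded by \eqref{2.12}, in view of \eqref{2.9}. So we may sum over all $p''\in\N^{n-d}$, using
\[
\sum_{p''}(\Lambda+\ell)^ie^{-\eps_1\ell/\Lambda}\le C\Lambda^{i+n-d}.
\]
Multiplication by $N^d$ and summation over $\tau$, $\theta$, $\sigma$ give \eqref{2.6}. The coefficient of $h^i$ contributes to $B_j$ with $j=i+n-d$.

This coefficient is a sum of integrals over faces of $\sigma$. The integrands contain at most $i$ derivatives in all of $\varphi_\tau$ and $\tilde\rho_\sigma$, taken at $h=0$. Remove the tangential derivatives from $\varphi_\tau$ by integration by parts, starting with the faces of highest dimension. This gives \eqref{2.7}. The bounds in $C^\infty(\sigma)$ follow from \eqref{2.10} with $\varphi=1$, and the last assertion follows from Lemma \ref{CT} (i).
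\end{proof}

\section{Matching with the continuous resolvent}

Let $Y(\varphi,\mu)=\Tr(\varphi f(P/\mu^2))$. In case (3) we only consider $\varphi=1$ from now on.

\begin{proposition}\label{fem}
There is a $\gamma\in(0,1)$, arbitrary in case {\rm (1)}, such that for all $N\ge1$ and $\mu>0$,
\begin{equation}\label{3.1}
|Y_N(\varphi,\mu)-Y(\varphi,\mu)|\le C\mu^{2k}(1+\mu^2)N^{-\gamma}\|\varphi\|_{C^1}.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to consider large $N$. In this proof, cells are those of $K_N$. Let $G$ and $G_N$ be the inverses of $P$ and $P_N$ on their ranges, extended by zero on the orthogonal complements in $L^2$. In case (3), use instead the diagonal operators on $\ell^2$ that have the same nonzero eigenvalues, in decreasing order. The $j$-th eigenvalue of $G$ is $O(j^{-2/n})$, by Weyl's law in case (1) and by Neumann bracketing in the other cases. We shall show that
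\begin{equation}\label{3.2}
\|G_N-G\|\le Ch^\gamma,\qquad\Tr G_N^{\,n+1}\le C .
\end{equation}

This implies \eqref{3.1}, as follows. We have $f(P/\mu^2)=\mu^{2k}G^k(1+\mu^2G)^{-k-1}$, and likewise for $P_N$. Since $k-1=n+1$, H\"older's inequality shows that $G_N^k-G^k$ is $O(h^\gamma)$ in trace norm. The last factors differ by $O(\mu^2h^\gamma)$ in operator norm. Finally, $Y_N(\varphi,\mu)=\Tr(\varphi_Nf(P_N/\mu^2))$, where $\varphi_N$ is constant on each cell and $|\varphi_N-\varphi|\le Ch\|\varphi\|_{C^1}$.

\emph{Case} (1). We use a Green kernel argument of the kind introduced in \cite{DP}. Let $S=d^*\Delta^{-1}$ on $(q+1)$-forms, with $\Delta^{-1}$ zero on harmonic forms. Let $\Pi_N$ be the orthogonal projection onto the differentials of Whitney $q$-forms, and let $S_N\beta$ be the Whitney primitive of $\Pi_N\beta$ of least norm. Then $G=SS^*$ and $G_N=S_NS_N^*$.

Let $I_N$ send a continuous form to the Whitney form with the same integrals over simplices. On each cell, $I_N$ is bounded in the supremum norm and reproduces the forms with constant coefficients in barycentric coordinates. The kernel of $S$ is $O(\dist^{1-n})$ and its gradient is $O(\dist^{-n})$ off the diagonal, the distance now being Riemannian. Hence, for bounded $\beta$,
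\[
\sup_c|S\beta-I_NS\beta|\le C\operatorname*{osc}_cS\beta\le Ch\sum_{c'}\frac{h^n}{(h+\dist(c,c'))^n}\sup_{c'}|\beta| .
\]
If $\beta$ is a Whitney form or is constant on each cell, then $h^n\sum_{c}\sup_{c}|\beta|^2\le C\|\beta\|^2$. For such $\beta$, Schur's test gives
\begin{equation}\label{3.3}
\|S\beta-I_NS\beta\|\le Ch\log N\,\|\beta\|.
\end{equation}
The same holds with $S^*$ in place of $S$.

Let $\beta=\Pi_N\beta$. On a closed cell, $S\beta$ is continuous and $dS\beta=\beta$ is smooth. So Stokes' formula holds on the faces of the cell, as one sees by shrinking the cell and mollifying. Thus $I_NS\beta$ is a Whitney primitive of $\beta$. Every primitive $u$ of $\beta$ satisfies $\|u\|^2=\|S\beta\|^2+\|u-S\beta\|^2$, so $S_N\beta$ is the Whitney primitive closest to $S\beta$. By \eqref{3.3}, $\|S_N-S\Pi_N\|\le Ch\log N$.

Next, let $u$ be a $q$-form in $L^2$, and let $\bar u$ be its orthogonal projection onto the forms that are constant on each cell. Since $S$ maps $L^2$ into $H^1$, the Poincar\'e inequality and duality give $\|S^*(u-\bar u)\|\le Ch\|u\|$. The form $\Delta^{-1}\bar u$ is $C^1$, so $I_NS^*\bar u=dI_N\Delta^{-1}\bar u$ lies in the range of $\Pi_N$. By \eqref{3.3} for $S^*$, we get $\|(1-\Pi_N)S^*\|\le Ch\log N$.

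Together these estimates give $\|S_N-S\|\le Ch\log N$, hence $\|G_N-G\|\le Ch\log N$. As $G_N$ has rank $O(N^n)$, the min-max principle gives $\Tr G_N^{\,n+1}\le C+CN^n(h\log N)^{n+1}\le C'$.

\emph{Case} (2). The min-max principle gives $\Tr G_N^{\,n+1}\le\Tr G^{n+1}$. For the norm estimate we use Meyers' theorem \cite{Me}: a weak solution of a uniformly elliptic divergence form equation, with bounded measurable coefficients and right-hand side in $L^2$, satisfies interior $W^{1,p}$ estimates for some $p>2$. It applies in bi-Lipschitz charts of $|K|$, after even reflection at the boundary.

Let $\|(1+P)u\|\le1$, and let $W_t$ be the $t$-neighborhood of the $(n-1)$-skeleton of $K$. Meyers' theorem and interior regularity in each simplex give
\[
\|du\|_{L^2(W_{2t})}\le Ct^{1/2-1/p},\qquad\|u\|_{H^2(|K|\setminus W_t)}\le C/t .
\]
Let $J_Nu$ be the piecewise linear function whose value at a vertex is the mean of $u$ over its star, in barycentric measure (cf.\ Cl\'ement \cite{Cl}). Up to scaling there are finitely many kinds of stars, and each satisfies a Poincar\'e inequality. So $\|u-J_Nu\|\le Ch\|du\|$, and the norm of $dJ_Nu$ on a cell is bounded by a constant times that of $du$ on the neighboring cells. Away from the skeleton the stars are centrally symmetric. There $J_N$ reproduces affine functions, and the $H^1$ error is bounded by $Ch$ times the local $H^2$ norm. Taking $t=h^{1/2}$, we find a $\gamma_0\in(0,1)$ such that
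\begin{equation}\label{3.4}
\|u-J_Nu\|_{H^1}+\|dJ_Nu\|_{L^2(W)}\le Ch^{\gamma_0}\|(1+P)u\|,
\end{equation}
where $W$ is the union of the cells that meet the skeleton. Now $G_Nv$ is the best piecewise linear approximation to $Gv$ in the seminorm $\|d\,\cdot\|$, and both have mean zero. So \eqref{3.2} holds with $\gamma=\gamma_0$.

\emph{Case} (3). Put $\widehat M=h^nM$ and $\widehat Q=h^{n-2}Q$, regarded as quadratic forms on piecewise linear functions. In the Kuhn triangulation of $\R^n$, a vertex lies in $(n+1)!$ cells and an axis-parallel edge lies in $n!$ cells. Comparing \eqref{2.2} with the exact integrals, we get
\[
0\le\widehat Q(u)-\|du\|^2\le C\|du\|^2_{L^2(W)},\qquad\bigl|\widehat M(u)-\|u\|^2\bigr|\le Ch\|u\|^2_{H^1}.
\]
The second estimate uses the trace inequality $\|u\|^2_{L^2(W)}\le Ch\|u\|_{H^1}^2$. Also $\widehat M(u)\le C\|u\|^2$, so the min-max principle gives the trace bound in \eqref{3.2}.

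Let $1=\xi_0>\xi_1\ge\dots$ be the eigenvalues of $(1+P)^{-1}$. Let $\xi_{j,N}$ be those of $(1+P_N)^{-1}$, completed by zeros. They are the max-min values of $\|u\|^2/\|u\|^2_{H^1}$ and of $\widehat M/(\widehat M+\widehat Q)$, respectively. Hence $\xi_{j,N}\le\xi_j+Ch$. On the span of the first $j+1$ eigenfunctions, $\|(1+P)u\|\le\xi_j^{-1/2}\|u\|_{H^1}$. Using its image under $J_N$ as a test space, we get from \eqref{3.4}
\[
\xi_{j,N}\ge\xi_j-Ch^{\gamma_0}\xi_j^{-1/2}.
\]
(If $h^{\gamma_0}\xi_j^{-1/2}$ is not small, this is trivial.) Since also $\xi_{j,N}\ge0$, we conclude that $|\xi_{j,N}-\xi_j|\le Ch^{2\gamma_0/3}$ for all $j$. The eigenvalues of $G$ are $\xi_j/(1-\xi_j)$, $j\ge1$, and similarly for $G_N$. So \eqref{3.2} holds with $\gamma=2\gamma_0/3$.
\end{proof}

Theorem \ref{lattice} gives only crude bounds on the $B_j$ for large $L$. We now obtain their leading asymptotics by comparing \eqref{2.6} with \eqref{3.1}. Set
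\[
A_j(\varphi,L)=L^{n-j}B_j(\varphi,L).
\]

\begin{theorem}\label{match}
There are functionals $A_j(\varphi)$, $j\in\N$, such that for every $\eps<\gamma$ and some $r=r(j,\eps)$,
\begin{equation}\label{3.5}
|A_j(\varphi,L)-A_j(\varphi)|\le CL^{-\eps}\|\varphi\|_{C^r},\qquad L\ge1 .
\end{equation}
Moreover,
\begin{equation}\label{3.6}
Y(\varphi,\mu)\sim\sum_{j\in\N}A_j(\varphi)\mu^{n-j}\quad\text{for }\mu\to\infty .
\end{equation}
\end{theorem}

\begin{proof}
Let $J>n$ and $\|\varphi\|_{C^r}\le1$, with $r\ge1$ as in \eqref{2.6}; we omit $\varphi$ from the notation. When $\mu,L\ge1$ and $N=\mu L$ is an integer, \eqref{2.6} and \eqref{3.1} give
\begin{equation}\label{3.7}
\Bigl|Y(\mu)-\sum_{j<J}A_j(L)\mu^{n-j}\Bigr|\le C\bigl(L^n\mu^{n-J}+\mu^{2k+2}L^{-\gamma}\bigr).
\end{equation}
We shall use that for arbitrary numbers $a_j$, by the invertibility of a Vandermonde matrix,
\begin{equation}\label{3.8}
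\sum_{j<J}|a_j|\mu^{n-j}\le C_J\max_{1\le i\le J}\Bigl|\sum_{j<J}a_j(i\mu)^{n-j}\Bigr| .
\end{equation}

First we remove the integrality condition. Given $\mu,L\ge1$, choose $\mu'\in[\mu,\mu+1/L]$ with $\mu'L\in\N$. We have $|Y(\mu)|+|\partial_\mu Y(\mu)|\le C\mu^{2k}$. So \eqref{3.7} at the points $i\mu'$, together with \eqref{3.8}, gives
\[
\sum_{j<J}|A_j(L)|\mu'^{\,n-j}\le C(L^n\mu^{n-J}+\mu^{2k+2}).
\]
Passing from $\mu'$ to $\mu$ therefore changes the left-hand side of \eqref{3.7} by at most $C/L$ times this bound. Thus \eqref{3.7} holds for all $\mu,L\ge1$.

For $L\le L'\le2L$, subtract the estimates \eqref{3.7} for $L$ and $L'$, and apply \eqref{3.8}. This gives
\[
|A_j(L)-A_j(L')|\le C\bigl(L^n\mu^{j-J}+\mu^{j+2k+2}L^{-\gamma}\bigr)\quad\text{for all }\mu\ge1 .
\]
Choose $\delta>0$ with $\delta(j+2k+2)\le\gamma-\eps$, then $J$ with $\delta(J-j)\ge n+1$, and take $\mu=L^\delta$. The right-hand side becomes $O(L^{-\eps})$, and summation over dyadic intervals proves \eqref{3.5}.

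To obtain \eqref{3.6} with remainder $O(\mu^{n-J_0})$, take $L=\mu^a$ in \eqref{3.7} and \eqref{3.5}, where $a\eps\ge J_0+2k+2$ and $J\ge J_0+an$.
\end{proof}

For the locality statement we need a pointwise version of \eqref{3.5}.

\begin{lemma}\label{point}
In the cases {\rm (1)} and {\rm (2)}, $L^{n-j}B_{j,\tau,\sigma,\alpha}(\cdot,L)$ converges in $C^\infty(\sigma)$ for $L\to\infty$, with error $O(L^{-\eps})$ for every $\eps<\gamma$.
\end{lemma}

\begin{proof}
Call a quantity \emph{small} if it is $O(L^{-\eps})$ for every $\eps<\gamma$, uniformly in $L'\in[L,2L]$. Fix $\tau$, and restrict $A_j(\cdot,L)-A_j(\cdot,L')$ to $C^\infty(\tau)$. This functional has the form
\[
\varphi\mapsto\sum_{\sigma,\alpha}\int_\sigma t_{\sigma,\alpha}\,\partial_\sigma^\alpha\varphi\,dy,
\]
where $t_{\sigma,\alpha}=O(L^n)$ in every $C^r$ norm. It suffices to show that all $C^r$ norms of the $t_{\sigma,\alpha}$ are small. We use downward induction on $\dim\sigma$ and, for fixed $\sigma$, on $|\alpha|$.

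Let $\pi=\prod_{v\in\sigma}x_v^{j+1}$ and $u=\pi t_{\sigma,\alpha}$. Write $u$ as a function of the $x_v$ with $v\in\sigma$ other than the first vertex; this extends it to $\tau$. Test the functional on
\[
\varphi=\pi u\prod_{v\in\tau\setminus\sigma}x_v^{\alpha_v}.
\]
This function vanishes to order $j+1$ on each face that does not contain $\sigma$. On $\sigma$ we have $\partial_\sigma^\beta\varphi=0$ unless $\beta\ge\alpha$. So all terms other than $\alpha!\int_\sigma u^2$ vanish or are covered by the induction hypothesis. With \eqref{3.5}, we get for each $\eps<\gamma$ an $r$ such that
\[
\|u\|_{L^2}^2\le CL^{-\eps}\|u\|_{C^r}.
\]
By interpolation, $\|u\|_{C^r}\le C\|u\|_{L^2}^{1-\vartheta}L^{n\vartheta}$ for every $r$ and every $\vartheta\in(0,1)$. It follows that $\|u\|_{L^2}$ is small, and then that each $\|u\|_{C^r}$ is small. Finally, Taylor's formula at the faces of $\sigma$ gives $\|t_{\sigma,\alpha}\|_{C^r}\le C\|u\|_{C^{r'}}$ with $r'=r+(j+1)(n+1)$.
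\end{proof}

\section{Determinants, locality and parity}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
We take $\varphi=1$ and omit it from the notation. Let $\omega(x)$ be an affine function of $\log x$. We claim that for every $\eps<\gamma$,
\begin{multline}\label{4.1}
\int_0^\infty Y_N(\mu)\,\omega(\mu/N)\frac{d\mu}\mu=\int_0^NY(\mu)\,\omega(\mu/N)\frac{d\mu}\mu\\
+\sum_{j=0}^nN^{n-j}\int_0^\infty\bigl(B_j(L)-1_{\{L>1\}}A_jL^{j-n}\bigr)\,\omega(1/L)\frac{dL}L+O(N^{-\eps}).
\end{multline}
The integrals in $L$ converge at $0$ since $B_j(L)=O(L^2)$, and at infinity by \eqref{3.5}.

Choose $\eps<\eps'<\gamma$, then $\delta>0$ with $(2k+2)\delta<\eps'-\eps$, and then $J>(n+1)/\delta$. Set $R=N^\delta$, and split the integral on the left into three pieces.

For $\mu\le R$, Proposition \ref{fem} allows us to replace $Y_N$ by $Y$. The error is $O(R^{2k+2}N^{-\gamma}\log N)$.

For $R\le\mu\le N$, we have by \eqref{2.6} and \eqref{3.6}
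\[
Y_N(\mu)-Y(\mu)=\sum_{j<J}\bigl(A_j(N/\mu)-A_j\bigr)\mu^{n-j}+O(N^n\mu^{-J}).
\]
The remainder is $O(1/N)$. The terms with $j>n$ are $O((\mu/N)^{\eps'}\mu^{-1})$, hence $O(N^{-\eps'})$. After the substitution $L=N/\mu$, the terms with $j\le n$ give the integrals in \eqref{4.1} over $1\le L\le N/R$. Extending these to infinity costs $O(R^n(R/N)^{\eps'}\log N)$.

For $\mu\ge N$, that is $L\le1$, we use \eqref{2.6} with $J=n+1$. This gives the integrals in \eqref{4.1} over $0<L\le1$, with error $O(1/N)$. All the errors are $O(N^{-\eps})$ after integration, so \eqref{4.1} is proved.

For a positive number $\lambda$ and $-1<\operatorname{Re}s<k$,
\begin{equation}\label{4.2}
2k\int_0^\infty f(\lambda/\mu^2)\mu^{-2s}\frac{d\mu}\mu=\frac{\Gamma(1+s)\Gamma(k-s)}{\Gamma(k)}\lambda^{-s}.
\end{equation}
The quotient of Gamma functions is $1-Hs+O(s^2)$, with $H=\sum_{1\le i<k}1/i$.

First take $\omega=2k$. By \eqref{4.2}, the left-hand side of \eqref{4.1} is the rank of $P_N$. This rank is an alternating sum of Betti numbers and of numbers of simplices of $K_N$. It is a polynomial in $N$ for large $N$, since the translates of a given simplex inside a given open face of $N|K|$ are counted by a binomial coefficient. By \eqref{3.6}, the right-hand side of \eqref{4.1} is a polynomial plus $2kA_n\log N+o(1)$. Hence
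\begin{equation}\label{4.3}
A_n=0 .
\end{equation}

Sum \eqref{4.2} over the positive eigenvalues of $P$, for $n/2<\operatorname{Re}s<k$. Then \eqref{3.6} gives the meromorphic extension of $\zeta(P,s)$. Let $Y^\circ(\mu)=Y(\mu)-\sum_{j<n}A_j\mu^{n-j}$. By \eqref{4.3} it is $O(\min\{\mu,\mu^{-1}\})$, and for $|\operatorname{Re}s|<\frac12$,
\begin{equation}\label{4.4}
2k\int_0^\infty Y^\circ(\mu)\mu^{-2s}\frac{d\mu}\mu=\frac{\Gamma(1+s)\Gamma(k-s)}{\Gamma(k)}\zeta(P,s).
\end{equation}
In particular, $\zeta(P,s)$ is regular at $0$.

Now take $\omega(x)=2k(2\log x-H)$. From the values and derivatives of \eqref{4.2} and \eqref{4.4} at $s=0$, we find
\begin{align*}
\int_0^\infty Y_N(\mu)\,\omega(\mu/N)\frac{d\mu}\mu&=\log\detp(N^{-2}P_N),\\
\int_0^\infty Y^\circ(\mu)\,\omega(\mu/N)\frac{d\mu}\mu&=\log\detp P-2\zeta(P,0)\log N .
\end{align*}
The part of the second integral where $\mu\ge N$ is $O(1/N)$. For $j<n$, the contribution of $A_j\mu^{n-j}$ to the first integral on the right of \eqref{4.1} is
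\[
N^{n-j}\int_1^\infty A_jL^{j-n}\omega(1/L)\frac{dL}L,
\]
which cancels the subtracted term there. This proves \eqref{1.1}, with
\begin{equation}\label{4.5}
b_j=\int_0^\infty B_j(L)\,\omega(1/L)\frac{dL}L,\qquad0\le j\le n .
\end{equation}

For (ii), write $B_j(L)=\sum_\sigma\int_\sigma B_{j,\sigma}(y,L)\,dy$, where $B_{j,\sigma}=\sum_{\tau\supset\sigma}B_{j,\tau,\sigma,0}$. Define
\begin{align*}
b_{j,\sigma}(y)&=\int_0^\infty B_{j,\sigma}(y,L)\,\omega(1/L)\frac{dL}L\qquad\text{for }j<n,\\
b_{n,\sigma}(y)&=\int_0^\infty\bigl(B_{n,\sigma}(y,L)-1_{\{L>1\}}B_{n,\sigma}(y,\infty)\bigr)\,\omega(1/L)\frac{dL}L .
\end{align*}
By Lemma \ref{point}, the limit $B_{n,\sigma}(y,\infty)$ exists and the integrals converge in $C^\infty(\sigma)$. The subtracted terms have total integral $A_n=0$, so \eqref{1.2} holds. The dependence on the data is as stated, by Theorem \ref{lattice}.

For (iii), the forms \eqref{2.2} that enter in $B_{j,\sigma}$ are determined by the star of $\sigma$. Group each $\sigma$ with its first vertex $x$. This shows that for each $L$, $B_j(L)$ is a universal linear function of the vector which counts the points $x\in\Omega\cap\Z^n$ according to the configuration of cubes at $x$. By \eqref{4.5}, the numbers $b_j$ for different domains satisfy every linear relation that holds between their counting vectors. So $b_j$ is also a linear function of this vector.
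\end{proof}

The local constant is absent in the following parity case. It is a lattice counterpart of the case of even-even symbols in odd dimensions in \cite{KV}, \cite{G}.

\begin{theorem}\label{parity}
Let $K$ be the Kuhn triangulation of the torus $\R^n/m\Z^n$, $m\ge3$, and let $g$ be any smooth metric on the torus. Then $b_j=0$ for odd $j$, in every form degree. In particular, when $n$ is odd, $\log\detp\Delta$ is exactly the constant term in the expansion of $\log\detp\Delta_N$ in the functions $N^i$ and $N^i\log N$.
\end{theorem}

\begin{proof}
Here $N|K|$ is $\R^n/mN\Z^n$ with its Kuhn triangulation. For a cell $\theta$ of $\R^n$, let $r_\theta(y,h)$ be the value $\rho(\theta)$ for the Kuhn lattice $\R^n$ with the metric $g(y+h(z-x_\theta))$. Fix $L$. By Lemma \ref{CT} (i), $r_\theta$ is smooth in $y\in\R^n/m\Z^n$ and $h\in[-1,1]$. By Lemma \ref{CT} (ii), a translate $c$ of $\theta$ in $N|K|$ satisfies $\rho(c)=r_\theta(hx_c,h)+O(N^{-\infty})$. Riemann sums of smooth periodic functions converge to infinite order, so
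\[
Y_N(1,N/L)=N^n\sum_\theta\int_{\R^n/m\Z^n}r_\theta(y,h)\,dy+O(N^{-\infty}),
\]
where $\theta$ runs through the cells modulo translations.

The map $z\mapsto-z$ preserves the Kuhn triangulation and its spaces of Whitney forms. Hence $r_\theta(y,-h)=r_{-\theta}(y,h)$, and the sum over $\theta$ is even in $h$. Comparison with \eqref{2.6} shows that $B_j(1,L)=0$ for odd $j$, and \eqref{4.5} gives $b_j=0$.

Finally, the logarithms of $\detp\Delta_N$ and $\detp(N^{-2}\Delta_N)$ differ by $2\log N$ times the rank of $\Delta_N$, which is a polynomial in $N$ for large $N$.
\end{proof}

The next two remarks show that the local constant cannot be omitted in general. They use that for $q=0$,
\begin{equation}\label{4.6}
\detp(M^{-1}Q)=M(1,1)\det Q_0/\det M,
\end{equation}
where $Q_0$ is $Q$ with one row and the corresponding column removed. This follows by differentiating $\det(Q+tM)$ at $t=0$.

\begin{remark}
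Let $n=2$ and $q=0$ in Theorem \ref{parity}. Let $g=e^{2u}g_0$, where $g_0$ is a constant metric of determinant one. Then $Q$ is independent of $u$, and $M$ is independent of $g_0$. By \eqref{4.6}, the change in $\log\detp\Delta_N$ from $g_0$ to $g$ is independent of $g_0$. By Polyakov's formula (cf.\ \cite{OPS}), the change in $\log\detp\Delta$ is
\[
\log\frac{\vol(g)}{\vol(g_0)}-\frac1{12\pi}\int|du|^2_{g_0}\,dz,
\]
which depends on $g_0$ when $u$ is not constant. So $b_2\ne0$ for some metrics on the two-torus.
\end{remark}

\begin{remark}
In odd dimensions, an irregular triangulation can contribute. Divide a circle of length $\ell$ into arcs of lengths $\ell_i$, $i\in\Z/m$, each parametrized with constant speed, and let $\varrho=2+\sqrt3$. Take $M$ and $Q$ in \eqref{4.6} to be the unscaled forms $\|u\|^2$ and $\|du\|^2$, and put $h_i=\ell_i/N$. Then $M(1,1)=\ell$ and $\det Q_0=\ell\prod_ih_i^{-N}$.

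Eliminate the interior vertices of the $i$-th arc from $M$. Up to exponentially small relative errors, this gives a factor $(h_i/6)^{N-1}\varrho^N/(2\sqrt3)$ in the determinant, and leaves the diagonal entry $\sqrt3\,h_i/6$ at each endpoint. Hence
\[
\detp(N^{-2}\Delta_N)=(1+o(1))\,N^2\ell^2\prod_i\Bigl(\frac6{\varrho\ell_i^2}\Bigr)^N\prod_i\frac{2\sqrt{\ell_i\ell_{i+1}}}{\ell_i+\ell_{i+1}} .
\]
Here $\detp\Delta=\ell^2$ and $\zeta(0)=-1$, in agreement with \eqref{0.1}. The last product is $e^{b_1}$. It has one local factor for each vertex of $K$, and it is less than $1$ unless all the arcs have the same length.
\end{remark}

\end{document}
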